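# Infinite torsion in Chow groups over $\overline{\mathbb Q}$ and in Griffiths groups of fourfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Chow groups and higher Chow groups of smooth projective varieties over $\overline{\mathbb Q}$ can have infinite $n$-torsion, in every degree and dimension not excluded by the classical finiteness theorems. In particular, the integral regulator can have infinite kernel over $\overline{\mathbb Q}$. The construction works over every algebraically closed field other than $\overline{\mathbb F}_p$. For each prime $\ell$ we obtain a complex fourfold whose Griffiths group of one-cycles is isomorphic to a countably infinite direct sum of copies of $\mathbb Z/\ell$. We also obtain a unirational fivefold with infinite unramified cohomology.

## 1. Introduction

Let $X$ be a smooth projective variety of dimension $d$ over an algebraically closed field, and let $n\ge2$ be invertible in that field. Over $\mathbb C$, Bloch's higher Chow groups carry integral regulators
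$$\mathrm{CH}^c(X,m)\longrightarrow H^{2c-m}_{\mathcal D}(X,\mathbb Z(c)).\tag{1.1}$$
Li [Li], building on [KLM], constructed an explicit such map in order to detect torsion cycles.

The $n$-torsion of the target is finite. So the first question about how much torsion a regulator can detect is whether $\mathrm{CH}^c(X,m)[n]$ is finite. The question matters most over $\overline{\mathbb Q}$, where for $m=0$ the Bloch–Beilinson conjectures predict that the kernel of (1.1) is torsion.

### Previous results

Write $\mathrm{Griff}^c(X)$ for the group of homologically trivial codimension $c$ cycles modulo algebraic equivalence.

* The group $\mathrm{CH}^c(X,m)[n]$ is finite unless $m+3\le c\le d-1$. This follows from work of Merkurjev, Suslin, Rost and Voevodsky; see [AZ, Lemma 2.4].
* Totaro [To1] found nonzero torsion cycles in the kernel of (1.1).
* Infinite $\ell$-torsion in Chow groups of complex varieties was found by Schoen, Rosenschon–Srinivas and Totaro [S1, S2, RS, To2]. These cycles are algebraically trivial.
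* Schreieder [Sch] for $n=2$, and Alexandrou [Al] for all $n$, found complex fivefolds with $\mathrm{Griff}^3(X)[n]$ infinite.
* For $m\ge1$, Alexandrou and Zhou [AZ] found complex varieties with infinitely many $n$-torsion cycles that are independent modulo $n$, in the full range above. They point out that the case $m=0$, $d=4$ is open.

All these examples of infinite $n$-torsion use transcendental parameters. Scavia [Sca] gives examples over fields of transcendence degree one over $\mathbb Q$. Over $\overline{\mathbb Q}$ itself, it is known that the *quotient* $\mathrm{CH}^2(X)/\ell$ can be infinite for $\ell>5$ [S2, Sca].

### New results

Write $(\mathbb Z/n)^{(\infty)}$ for a countably infinite direct sum of copies of $\mathbb Z/n$.

**Theorem A.** *Let $k$ be an algebraically closed field that is not algebraic over a finite field, and let $n\ge2$ be invertible in $k$. Suppose $m\ge0$ and $m+3\le c\le d-1$. There is a smooth projective $d$-fold $X$ over $k$ such that $\mathrm{CH}^c(X,m)$ has a direct summand $T\cong(\mathbb Z/n)^{(\infty)}$. The variety and the cycles in $T$ are defined over $\overline{\mathbb Q}$ or $\overline{\mathbb F_p(t)}$. One can also arrange the following.*

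1. *If $m=0$, then $T$ is homologically trivial and maps isomorphically onto a direct summand of $\mathrm{Griff}^c(X)$.*
2. *If $k=\mathbb C$, then $T$ is killed by any finitely many prescribed homomorphisms (1.1), such as those of Bloch and Li.*

The range is optimal. To my knowledge these are the first examples of infinite $n$-torsion over $\overline{\mathbb Q}$, and the first fourfolds with infinite torsion in a Griffiths group over $\mathbb C$. The case $(c,m,d)=(3,0,4)$ settles the case left open in [AZ].

Schreieder remarks in [Sch] that the isomorphism type of a Griffiths group is not known in any nontrivial example. We determine it for a family of examples.

**Theorem B.** *For every prime $\ell$ there are smooth projective surfaces $\mathcal E$ and $S'$ over $\overline{\mathbb Q}$ such that*
$$\mathrm{Griff}^3\big((\mathcal E\times S')_{\mathbb C}\big)\cong(\mathbb Z/\ell)^{(\infty)}.$$
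*For $\ell=2$ one can take a K3 surface and an Enriques surface.*

Unirational complex varieties can have nonzero unramified cohomology in every degree $\ge2$ [AM, CTO, As]. With coefficients $\mathbb Z/n$, it is finite in degrees $\le3$ [CTV]. Finiteness fails in the next degree.

**Theorem C.** *For every $n\ge 2$ there is a smooth projective unirational variety $X$ over $\overline{\mathbb Q}$, of dimension $n+3$, such that both $H^4_{\rm nr}(X,\mathbb Z/n)$ and $\mathrm{Griff}^3(X)$ contain $(\mathbb Z/n)^{(\infty)}$. The same holds for $X_{\mathbb C}$. For $n=2$, $X$ is birational to a conic bundle over $\mathbb P^4$.*

Along the way we obtain threefolds with $\mathrm{CH}^2/n$ infinite over every field allowed in Theorem A (Corollary 4.3). Our varieties depend on $n$, and we prove nothing over $\overline{\mathbb F}_p$.

### Method

The earlier infinite examples rest on $p$-adic Hodge theory, through the theorem of Bloch–Esnault [BE] or its prismatic variant. We use explicit symbols instead.

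We build an elliptic surface over a curve $B$, and a cohomology class that vanishes above an infinite set $\Sigma\subset B$ because of isogenies. Its product with any function whose divisor lies in $\Sigma$ is unramified. One place of the ground field detects these products. A second place shows that they have arbitrarily large Galois orbits.

Several ideas come from earlier work:

* unramified products of symbols, from [AM, CTO];
* detection by Tate curves, from Gabber [Ga];
* special fibres and Galois actions as a source of infinitely many cycles, from [S2];
* the link between unramified classes and torsion cycles, from [Voi, Sch].

Classes related to those in Section 6 appear in [BO, HN].

## 2. Preliminaries

From now on $k=\overline{\mathbb Q}$ or $\overline{\mathbb F_p(t)}$, and $n$ is invertible in $k$. Put $N=n^2$. Fix a primitive $N$-th root of unity $\zeta$, and use it to trivialize Tate twists.

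For a field $F\supset k$, write $H^i(F)=H^i(F,\mathbb Z/n)$, and write $(a_1,\dots,a_i)$ for the cup product of Kummer classes. Recall that $H^i(F)=0$ for $i>\operatorname{trdeg}_kF$, and likewise with coefficients $\mathbb Z/n^2$.

For $X$ smooth and projective, $H^i_{\rm nr}(X)\subset H^i(k(X))$ is the subgroup of classes with zero residue along all divisors. We use the following standard facts [CT, Ro].

* This group depends only on $k(X)$, and it is unchanged by purely transcendental extensions.
* Restriction and corestriction preserve unramified classes, and Chow correspondences act on them.
* An unramified class comes from $H^i(\mathcal O_{X,x})$ for every point $x\in X$.

We also use the norm residue theorem [Voe]. It implies that $H^{i-1}(F,\mathbb Z/n^2)\to H^{i-1}(F)$ is onto, hence that $H^i(F)\to H^i(F,\mathbb Z/n^2)$ is injective. Therefore:
$$\text{a class in }H^i(F,\mathbb Z/n^2)\text{ killed by }n\text{ has zero reduction modulo }n.\tag{2.1}$$

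### Large groups

Call a $\mathbb Z/n$-module $M$ **large** if $(n/\ell)M$ is infinite for every prime $\ell\mid n$. Since $M$ is a direct sum of cyclic groups, this means that $M$ contains $(\mathbb Z/n)^{(\infty)}$. A module with a large subquotient is large. Largeness is invariant under maps with finite kernel and cokernel.

**Lemma 2.1.** *Let $X$ be smooth and projective, and put $H=\mathrm{CH}^{m+3}(X,m)$. If the cokernel of*
$$H^{m+4}_{\rm nr}(X,\mathbb Z/n^2)\to H^{m+4}_{\rm nr}(X)$$
*is large, then the image of $H[n]\to H/n$ is large.*

*Proof.* Let $\nu\in\{n,n^2\}$. By [Voe, GL], the motivic complex $\mathbb Z/\nu(c)$ is the truncation $\tau_{\le c}$ of the derived direct image of $\mu_\nu^{\otimes c}$ on the Zariski site. This gives exact sequences
$$H^{c+1}_{\text{ét}}(X,\mathbb Z/\nu)\to H^{c+1}_{\rm nr}(X,\mathbb Z/\nu)\to H^{c+2}_M(X,\mathbb Z/\nu(c))\to H^{c+2}_{\text{ét}}(X,\mathbb Z/\nu),\tag{2.2}$$
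compatible with reduction modulo $n$. The outer groups are finite.

Take $c=m+3$, so that $H=H_M^{c+3}(X,\mathbb Z(c))$. By hypothesis and (2.2), the cokernel of
$$H_M^{c+2}(X,\mathbb Z/n^2(c))\to H_M^{c+2}(X,\mathbb Z/n(c))$$
is large. The Bockstein sequences identify this cokernel with $H[n]/nH[n^2]$, which is the image of $H[n]$ in $H/n$. ∎

### Gauss norms and Tate curves

Suppose $k$ carries a nontrivial non-archimedean absolute value with $|n|=1$. Let $L\supset k$ be a complete valued field with $|L^*|=|k^*|$. Let $L\{z\}$ be the completion of $L(z)$ for the Gauss norm $|\sum a_iz^i|=\max|a_i|$. It again has value group $|k^*|$.

**Lemma 2.2.** *If $\alpha\in H^i(L)$, $\alpha'\in H^{i+1}(L)$ and $\alpha\cup(z)+\alpha'=0$ over $L\{z\}$, then $\alpha=0$.*

*Proof.* The value group is divisible, so the inertia groups of both fields have order prime to $n$. Their cohomology is therefore that of their residue fields, $\widetilde L$ and $\widetilde L(z)$. Take the residue at $z=0$. ∎

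For $Q\in L$ with $0<|Q|<1$, let $\mathrm{Tate}(Q)=\mathbb G_m/Q^{\mathbb Z}$. Its function field consists of the $Q$-periodic quotients of everywhere convergent Laurent series in $z$ [Ta]. It therefore embeds in $L\{z\}$.

The series $\theta(z)=\prod_{i\ge0}(1-Q^iz)\prod_{i\ge1}(1-Q^i/z)$ satisfies $\theta(Qz)=-z^{-1}\theta(z)$. If $\tau\in L^*$ and $\tau^N=Q^j$, it follows that the functions with divisor $N[\tau]-N[1]$ are
$$\lambda\, z^{-j}\big(\theta(z/\tau)/\theta(z)\big)^N,\qquad\lambda\in L^*.\tag{2.3}$$

## 3. A covering of a modular curve

### The modular curve

Let $K_0=\mathbb Q(\zeta)$ or $\mathbb F_p(\zeta)(t)$. Since $N\ge4$, the curve $Y_1(N)$ is a fine moduli space of pairs $(E_b,P_b)$, where $P_b$ is a point of exact order $N$ on an elliptic curve.

Over $R=\mathbb Z[1/N,\mu_N]$, the compactification $X_1(N)$ is smooth and proper, and its cusps are disjoint sections. Two of them, $b_+$ and $b_-$, have completed coordinate rings $R[[q]]$ with universal pairs
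$$(\mathrm{Tate}(q),\zeta)\qquad\text{and}\qquad(\mathrm{Tate}(q^N),q)$$
respectively [KM, Chapters 8 and 10].

The divisor class $[b_+]-[b_-]$ has finite order $a$ over $k$. In characteristic zero this is the Manin–Drinfeld theorem. In characteristic $p$ it holds because the class is defined over a finite field. Choose $g\in K_0(X_1(N))$ with
$$\operatorname{div}g=a[b_+]-a[b_-].$$
By minimality of $a$, the map $g:X_1(N)\to\mathbb P^1$ is separable.

At all but finitely many non-archimedean places of $K_0$, the divisor of $g$ on the smooth model has no vertical component. Call these places *good*. At a good place, $|g|=1$ at the other cusps. Moreover, for every complete valued extension $L$ and every $b\in Y_1(N)(L)$:

* **(+)** $|g(b)|<1$ if and only if $(E_b,P_b)\cong(\mathrm{Tate}(q),\zeta)$ for some $q\in L$. In that case $|g(b)|=|q|^a$.
* **(−)** If $|g(b)|>1$, then $(E_b,P_b)\cong(\mathrm{Tate}(q^N),q)$ for some $q\in L$.

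Indeed, the inequalities say that $b$ reduces to $b_+$ or $b_-$, where $g$ is $q^{\pm a}$ times a unit.

### The covering

Choose a prime $r\nmid a$ that is invertible in $k$. Choose two distinct good places at which $Nr$ is a unit, and extend them to absolute values $|\cdot|$ and $|\cdot|'$ on $k$. Unless stated otherwise, completions refer to $|\cdot|$. Choose $\pi,\varepsilon\in K_0^*$ with
$$|\pi|<1<|\pi|',\qquad|\varepsilon|<1,\qquad|\varepsilon|'<1.$$

Let $(E,P)$ be the pair over $k$ corresponding to a point where $g=\varepsilon$. By (+), it has the form $(\mathrm{Tate}(q),\zeta)$ over each of the two completions of $k$. Put
$$\Sigma_0=\{b\in Y_1(N)(k):\text{some isogeny }E\to E_b\text{ sends }P\text{ to }P_b\}.$$

Let $B\to X_1(N)$ be the covering of smooth projective curves over $k$ defined by
$$y^r=1+\pi g.$$
It is connected because $r\nmid a$. Let $\Sigma\subset B(k)$ be the preimage of $\Sigma_0$, and put
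$$U=\{x\in B(k):|y(x)-1|<1\}.$$

Let $K/K_0$ be a finite extension over which $(E,P)$ is defined, and let $G=\operatorname{Aut}(k/K)$. The set $\Sigma$ is $G$-stable. We may enlarge $K$ by finite extensions later.

**Lemma 3.1.**

1. *Above each $b\in\Sigma_0$ there are $r$ points of $B$, exactly one of which lies in $U$.*
2. *For every finite extension $K'/K$ there is $b\in\Sigma_0$ such that $\operatorname{Aut}(k/K'(b))$ permutes these $r$ points transitively.*

*Proof.* (1) Every homomorphism of Tate curves is induced by $z\mapsto z^i$ for some integer $i$ [Ta]. So none sends $\zeta$ to the point $q$ of $\mathrm{Tate}(q^N)$. By (−), $|g(b)|\le1$, and thus $|\pi g(b)|<1$. The roots of $y^r=1+\pi g(b)$ therefore reduce to the $r$ distinct $r$-th roots of unity.

(2) Let $M$ be the completion of $K'$ for $|\cdot|'$, with valuation normalized by $\operatorname{ord}M^*=\mathbb Z$. Write $(E,P)_M=(\mathrm{Tate}(q),\zeta)$, and let $q_j$ be an $r^j$-th root of $q$.

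The pair $(\mathrm{Tate}(q_j),\zeta)$ is the quotient of $(E,P)$ by the subgroup generated by the torsion point $q_j$. It therefore defines a point $b_j\in\Sigma_0$, and $K'(b_j)\subset M(q_j)$.

In the maximal unramified extension of $M$, every unit is an $r^j$-th power. Hence the value group of $M(q_j)$ is $\mathbb Z+\mathbb Z\operatorname{ord}q_j$. For large $j$ this is $r^{-i}\mathbb Z$, where $i\ge1$ and $r^i$ is the denominator of $\operatorname{ord}q_j$.

Since $\operatorname{ord}\pi<0$ and $\operatorname{ord}q_j\to0$, property (+) gives, for large $j$,
$$\operatorname{ord}(1+\pi g(b_j))=\operatorname{ord}\pi+a\operatorname{ord}q_j.$$
This number has denominator exactly $r^i$, so it is not divisible by $r$ in the value group. Thus $1+\pi g(b_j)$ is not an $r$-th power in $K'(b_j)$. As $r$ is prime, $y^r-(1+\pi g(b_j))$ is irreducible over that field. ∎

### A criterion for largeness

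Define a $G$-stable group and a homomorphism by
$$\mathcal A=\{f\in k(B)^*: n\mid\operatorname{ord}_xf\text{ for all }x\notin\Sigma\},\qquad \rho(f)=\sum_{x\in U}\operatorname{ord}_xf\in\mathbb Z/n.$$

**Proposition 3.2.** *Let $\Phi$ be a homomorphism from $\mathcal A$ to a $\mathbb Z/n$-module. If $\ker\Phi$ is $G$-stable and contained in $\ker\rho$, then $\Phi(\mathcal A)$ is large.*

*Proof.* Suppose $\Phi(\mathcal A^{n/\ell})$ is finite for some prime $\ell\mid n$. Choose representatives in $\mathcal A^{n/\ell}$ for its elements, and choose $x_0\in\Sigma$. All of these are defined over a finite extension $K'/K$.

Since $\ker\Phi$ is $G$-stable, we have $(\sigma f/f)^{n/\ell}\in\ker\Phi$ for all $f\in\mathcal A$ and $\sigma\in\operatorname{Aut}(k/K')$. Hence
$$\rho(\sigma f)\equiv\rho(f)\pmod\ell.\tag{3.1}$$

By Lemma 3.1 there are $x\in\Sigma\cap U$ and $\sigma\in\operatorname{Aut}(k/K')$ with $\sigma x\notin U$. Since $\operatorname{Pic}^0(B)$ is divisible, there is $f$ with $\operatorname{div}f\equiv[x]-[x_0]\pmod n$. Then $f\in\mathcal A$ and $\rho(f)-\rho(\sigma f)=1$. This contradicts (3.1). ∎

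## 4. Unramified symbols

### The varieties

**The surface $\mathcal E$.** Let $\mathcal E\to B$ be the minimal smooth projective elliptic surface obtained by pulling back the universal curve. Let $u\in k(\mathcal E)^*$ have divisor $N[P^{\rm univ}]-N[O]$ on the generic fibre.

**The curve $E_0$.** Identify $(E,P)$ with $(\mathrm{Tate}(q),\zeta)$ over the completion $\hat k$. Let $P'\in E(k)$ be the torsion point corresponding to an $N$-th root of $q$. Choose $w,e\in k(E)^*$ with
$$\operatorname{div}w=N[P]-N[O],\qquad\operatorname{div}e=N[P']-N[O].$$
Let $E_0\to E$ be the covering defined by $\sqrt[n]w$. It is étale, and it is connected because $P$ has exact order $N$. So $E_0$ has genus one, and $\mu_n$ acts on it by translations. Put
$$V=\mathcal E\times E_0.$$

**The curve $C$.** Let $C$ be the smooth projective curve
$$v^n=\gamma(s),\qquad\gamma(s)=\frac{1-\varepsilon/s}{1-\varepsilon s}.$$
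It is totally ramified over $s=0,\varepsilon,1/\varepsilon,\infty$. In particular the divisor of $s$ on $C$ is divisible by $n$.

Enlarge $K$ so that $u$, $w$ and $e$ are defined over it.

### Unramifiedness

The classes $(w)$ and $(e)$ come from $H^1_{\text{ét}}(E,\mathbb Z/n)$. Their pullbacks under addition $E\times E\to E$ are therefore $(w_1)+(w_2)$ and $(e_1)+(e_2)$, where subscripts indicate the factor. Also $(w,e)=0$ in $H^2(k(E))$. Pulling this relation back by addition and by the two projections gives
$$(w_1,e_2)+(w_2,e_1)=0\quad\text{in }H^2(k(E\times E)).\tag{4.1}$$

**Proposition 4.1.** *Let $Z$ be smooth and projective, and let $\beta\in H^i_{\rm nr}(Z)$ satisfy $(w)\times\beta=0$ in $H^{i+1}(k(E\times Z))$. Then $(f,u)\times\beta$ is unramified on $\mathcal E\times Z$ for every $f\in\mathcal A$.*

*Proof.* Residues can occur only along divisors $D\times Z$ with $D\subset\mathcal E$ a curve. There the residue is $\partial_D(f,u)\times\beta$.

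If $D$ dominates $B$, then $\operatorname{ord}_Df=0$ and $n\mid\operatorname{ord}_Du$. So $\partial_D(f,u)=0$.

If $D$ lies over $x\notin\Sigma$, then modulo $n$-th powers $f$ is a unit at $x$. So $\partial_D(f,u)$ is the Kummer class of a constant, which is zero.

Suppose $D$ lies over $x\in\Sigma$, with image $b\in\Sigma_0$. Then $D=E_b$. Since $H^2(k(B))=0$, we may multiply $u$ by an element of $k(B)^*$ without changing $(f,u)$. So we may assume $\operatorname{ord}_Du=0$. Then $\partial_D(f,u)$ is a multiple of $(u|_D)$, and $u|_D$ has divisor $N[P_b]-N[O]$.

Let $\psi:E\to E_b$ be an isogeny with $\psi(P)=P_b$. Its dual $\hat\psi$ satisfies $\hat\psi^*([P]-[O])\sim[P_b]-[O]$. Hence $(u|_D)=\hat\psi^*(w)$. The residue is thus a multiple of $(\hat\psi\times1)^*((w)\times\beta)=0$. ∎

### Nonvanishing

The extension $k(B)/k(y)$ is finite and separable, because $g$ is separable. Let $L_\mu$ run over the completions of $k(B)$ at the finitely many extensions $\mu$ of the Gauss norm of $k(y)$. Each has value group $|k^*|$, and
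$$k(B)\otimes_{k(y)}\hat k\{y\}=\prod_\mu L_\mu.$$
Put $\Omega_\mu=L_\mu\{z_1\}\{z_2\}$.

**Proposition 4.2.**

1. *There are embeddings $k(V)\subset\Omega_\mu$ with the following property: if $f\in k(B)^*$ and $(f,u,e)$ vanishes over every $\Omega_\mu$, then $\rho(f)=0$.*
2. *For every $j\ge0$, the classes $(f,u,e,s_1,\dots,s_j)$ with $f\in\mathcal A$ form a large subgroup of $H^{j+3}(k(V\times C^j))$.*

*Proof.* (1) In $L_\mu$ we have $|g|=|y^r-1|/|\pi|>1$. By (−), the generic fibre of $\mathcal E$ with its marked point becomes $(\mathrm{Tate}(q^N),q)$ over $L_\mu$. By (2.3), we obtain an embedding $k(\mathcal E)\subset L_\mu\{z_1\}$ in which $u$ is $\lambda z_1^{-1}$ times an $n$-th power, with $\lambda\in L_\mu^*$.

Now apply (2.3) to $E$ over $L_\mu\{z_1\}$. This embeds $k(\mathcal E\times E)$ in $\Omega_\mu$. The constants occurring for $w$ and $e$ lie in the algebraically closed field $\hat k$. So $w$ becomes an $n$-th power, and $e$ becomes $z_2^{-1}$ times an $n$-th power. The embedding therefore extends to $k(V)$, and
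$$(f,u,e)=(f,\lambda z_1^{-1},z_2^{-1})\quad\text{over }\Omega_\mu.$$

If this class vanishes, two applications of Lemma 2.2 show that $f$ is an $n$-th power in $L_\mu$. If this holds for all $\mu$, then
$$\operatorname{Norm}_{k(B)/k(y)}f=\text{const}\cdot\prod_{y(x)\ne\infty}(y-y(x))^{\operatorname{ord}_xf}$$
is an $n$-th power in $\hat k\{y\}$. Scale it by a constant to have absolute value one, and reduce to the residue field. The reduction is an $n$-th power, and its order at $y=1$ is $\sum_{x\in U}\operatorname{ord}_xf$. Hence $\rho(f)=0$.

(2) For the Gauss norm, $|\gamma(s)-1|<1$. So $\gamma(s)$ is an $n$-th power in the completion, and $k(V\times C^j)$ embeds in $\Omega_\mu\{s_1\}\cdots\{s_j\}$.

By Lemma 2.2 and part (1), the kernel of $f\mapsto(f,u,e,s_1,\dots,s_j)$ lies in $\ker\rho$. It is $G$-stable because $u$, $e$ and the $s_i$ are defined over $K$. Apply Proposition 3.2. ∎

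**Corollary 4.3.** *The classes $\alpha_f=(f,u,e)$, $f\in\mathcal A$, are unramified on the threefold $V$. Both $H^3_{\rm nr}(V)$ and $\mathrm{CH}^2(V)/n$ are large.*

*Proof.* Since $(w)=0$ on $E_0$, identity (4.1) gives $(w)\times(e)=0$ over $k(E\times E_0)$. Apply Propositions 4.1 and 4.2, and then (2.2) with $c=2$. ∎

## 5. Proof of Theorem A

Let $\mu_n$ act on $E_0\times C$ by multiplying both $\sqrt[n]w$ and $v$. The action is free, so
$$S=(E_0\times C)/\mu_n$$
is a smooth projective surface. Fix $m\ge0$ and put
$$\widetilde X=\mathcal E\times(E_0\times C)\times C^m=V\times C^{m+1},$$
with $\mu_n$ acting on the factor in parentheses.

**Proposition 5.1.** *Let $X$ be smooth and projective with $k(X)\subset k(\widetilde X)^{\mu_n}$. Suppose every class $(f,u,e,s_1,\dots,s_{m+1})$, $f\in\mathcal A$, is the restriction of an unramified class on $X$. Then for $H=\mathrm{CH}^{m+3}(X,m)$, the image of $H[n]\to H/n$ is large.*

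*Proof.* By Proposition 4.2, the map $H^{m+4}_{\rm nr}(X)\to H^{m+4}_{\rm nr}(\widetilde X)$ has large image. By Lemma 2.1, it suffices to show that this map kills all reductions of unramified classes with coefficients $\mathbb Z/n^2$.

Such a class restricts to a $\mu_n$-invariant class $\alpha\in H^{m+4}_{\rm nr}(\widetilde X,\mathbb Z/n^2)$. Translations of $E_0$ act trivially on this group. Indeed, the graph of a translation differs from the diagonal by an algebraically trivial cycle, and such a cycle is divisible by $n^2$ in the Chow group.

So $\alpha$ is invariant under $\mu_n$ acting on the first factor $C$ alone. The quotient by this action is $V\times\mathbb P^1\times C^m$. Thus $n\alpha$ is the restriction of
$$\operatorname{cores}\alpha\in H^{m+4}_{\rm nr}(V\times\mathbb P^1\times C^m,\mathbb Z/n^2)=H^{m+4}_{\rm nr}(V\times C^m,\mathbb Z/n^2).$$
This group is zero, since $\dim(V\times C^m)=m+3$. Hence $n\alpha=0$, and $\alpha$ has zero reduction by (2.1). ∎

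*Proof of Theorem A.* The classes $(e)$ and $(s)$ are unramified on $S$, since the divisors of $e$ and $s$ are divisible by $n$ on the étale cover $E_0\times C$. So
$$\beta=(e,s)\in H^2_{\rm nr}(S).$$
The field $k(S)$ contains $\sqrt[n]w/v$. Hence $(w,s)=(\gamma(s),s)$ over $k(S)$, and this is zero because it comes from $k(s)$. By (4.1),
$$(w)\times\beta=0\quad\text{over }k(E\times S).\tag{5.1}$$

Proposition 4.1, applied to $Z=S\times C^m$, now shows that
$$X_0=\mathcal E\times S\times C^m$$
satisfies the hypothesis of Proposition 5.1.

Put $X=X_0\times\mathbb P^{d-m-4}$ and $H=\mathrm{CH}^c(X,m)$. Since $m+3\le c\le d-1$, the projective bundle formula makes $\mathrm{CH}^{m+3}(X_0,m)$ a direct summand of $H$. So $H[n]$ has large image in $H/n$.

Every field allowed in the theorem is an algebraically closed extension $k'$ of one of our fields $k$. Put $H'=\mathrm{CH}^c(X_{k'},m)$. The map $H/n\to H'/n$ is injective: a relation over $k'$ spreads out over a smooth $k$-variety, and can be restricted to a $k$-point.

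Integral cohomology and Deligne cohomology have finite $n$-torsion. So the cycle class maps (if $m=0$) and the prescribed regulators (if $k'=\mathbb C$) all vanish on a subgroup $M\subset H[n]$ of finite index. The image of $M$ in $H'/n$ is still large.

Choose a free submodule $(\mathbb Z/n)^{(\infty)}$ of that image and lift a basis to $M$. The lifts generate a subgroup $T\cong(\mathbb Z/n)^{(\infty)}$ of $H'$ that injects into $H'/n$. Free $\mathbb Z/n$-modules are injective over $\mathbb Z/n$, so there is a retraction
$$H'\to H'/n\to T.$$
Thus $T$ is a direct summand.

If $m=0$, algebraically trivial cycles form a divisible group, so the retraction kills them. Hence $T$ is also a direct summand of the Griffiths group. ∎

## 6. Proof of Theorem B

Take $k=\overline{\mathbb Q}$ and $n=\ell$.

Since $\gamma(1/s)=1/\gamma(s)$, the curve $C$ has the involution $\iota(s,v)=(1/s,1/v)$. Let $\iota$ act on $E_0$ by $-1$, for an origin above $O$. Then $\mu_\ell$ and $\iota$ generate a dihedral group $D$ of order $2\ell$, acting faithfully on each of the two curves.

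The quotient $(E_0\times C)/D=S/\iota$ has only nodes. Let $S'$ be its minimal resolution, and put $X=\mathcal E\times S'$.

**Step 1: the group $\mathrm{Griff}^3(X_{\mathbb C})$ is killed by $\ell$.** We work over $\mathbb C$ in this step.

The surface $S'$ has an elliptic fibration over $C/D=\mathbb P^1$, with coordinate $\eta=s+1/s$. Over $\eta=\pm2$, the stabilizers have order two and act on $E_0$ by inversions. These give two fibres of type $I_0^*$. Over $\eta=\infty$ and $\eta=\varepsilon+1/\varepsilon$, the stabilizer is $\mu_\ell$. These give two smooth fibres of multiplicity $\ell$. All other fibres are smooth and reduced.

So the Euler number is $12$. An elliptic surface with positive Euler number has the fundamental group of its base orbifold [FM, Chapter II], which here is $\mathbb Z/\ell$. Therefore
$$q(S')=p_g(S')=0,\qquad\operatorname{NS}(S')_{\rm tors}\cong\mathbb Z/\ell.$$
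As $S'$ is not of general type, $\mathrm{CH}_0(S')=\mathbb Z$ by [BKL].

Kahn [Ka] proved that, for a complex surface with $\mathrm{CH}_0=\mathbb Z$, the smallest multiple of the diagonal admitting a Bloch–Srinivas decomposition is the exponent of $\operatorname{NS}_{\rm tors}$. Hence
$$\ell\,\Delta_{S'}=S'\times z+\Gamma\quad\text{in }\mathrm{CH}^2(S'\times S').$$
Here $z$ is a zero-cycle, and $\Gamma$ is pushed forward from $W\times S'$ for a smooth projective, possibly disconnected, curve $W\to S'$.

Let this identity act on a homologically trivial one-cycle of $\mathcal E\times S'$. The action of the first term factors through its pushforward to $\mathcal E$, a homologically trivial divisor. The action of the second factors through its pullback to $\mathcal E\times W$, a homologically trivial zero-cycle. Both are algebraically trivial, which proves the claim.

**Step 2: there is $\beta'\in H^2_{\rm nr}(S')$ restricting to $\beta=(e,s)$, with $(w)\times\beta'=0$.**

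Suppose $\ell$ is odd. The involution $\iota$ negates both $(e)$ and $(s)$, so it fixes $\beta$. Take $\beta'=\frac12\operatorname{cores}_{k(S)/k(S')}\beta$. The vanishing follows from (5.1) and the projection formula.

Suppose $\ell=2$. Write $k(E)=k(\xi)(\sqrt\phi)$ in Weierstrass form, with $\phi$ a cubic in $\xi$. Then $(w)=(\xi-\xi_w)$ and $(e)=(\xi-\xi_e)$, where $\xi_w$ and $\xi_e$ are the coordinates of the $2$-torsion points $2P$ and $2P'$. Put
$$\beta'=(\xi-\xi_e,\ \eta+2)\in H^2(k(S')).$$
It restricts to $\beta$, because $\eta+2=(s+1)^2/s$.

Both entries have even order along every divisor of $S$, and $S\to S/\iota$ is étale outside finitely many points. So $\beta'$ can have residues only along the exceptional curves of $S'$. These are disjoint smooth rational curves. Since residue maps form a complex, each of these residues lies in $H^1_{\rm nr}(\mathbb P^1)=0$. Thus $\beta'$ is unramified.

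By (4.1), the class
$$(w_1,\xi-\xi_e)+(\xi-\xi_w,e_1)\in H^2(k(E\times\mathbb P^1_\xi))\tag{6.1}$$
dies on adjoining $\sqrt{\phi(\xi)}$. By the exact sequence for a quadratic extension, it is a cup product with $(\phi)$.

The $D$-extensions $k(E_0)/k(\xi)$ and $k(C)/k(\eta)$ both become $k(E_0\times C)$ over $k(S')$. The classes $(\phi)$ and $(\xi-\xi_w)$ are characters of the first extension. Over $k(S')$ they therefore come from $k(\eta)$, and their products with $(\eta+2)$ vanish. Multiplying (6.1) by $(\eta+2)$ over $k(E\times S')$ now gives $(w)\times\beta'=0$.

**Step 3: conclusion.** By Step 2 and Proposition 4.1, the variety $X$ satisfies the hypothesis of Proposition 5.1 with $m=0$. As in the proof of Theorem A, $\mathrm{Griff}^3(X_{\mathbb C})$ is infinite. It is countable, and it is killed by $\ell$. Hence it is isomorphic to $(\mathbb Z/\ell)^{(\infty)}$.

For $\ell=2$, the canonical bundle formula shows that $S'$ is an Enriques surface. Also $X_1(4)\cong\mathbb P^1$, so $a=1$ and we may take $r=2$. The universal curve has singular fibres $I_1$ at $b_+$, $I_4$ at $b_-$, and $I_1^*$ at the third cusp. The double cover $B$ is branched at $b_-$ and at one non-cuspidal point.

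So $B\cong\mathbb P^1$, and $\mathcal E$ has singular fibres $I_8,I_1,I_1,I_1^*,I_1^*$. Its Euler number is $24$, so it is a K3 surface. ∎

## 7. Proof of Theorem C

Take $k=\overline{\mathbb Q}$. We realize the classes $\alpha_f$ of Corollary 4.3 as residues on a rational fourfold. We then kill those residues with a single Severi–Brauer variety.

The subfield $F=k(y,u,e)$ of $k(V)$ is purely transcendental of degree three. Write $k(V)=F(\omega)$, with $\omega$ defined over $K$, and let $h\in F[t]$ be the minimal polynomial of $\omega$. For $f\in\mathcal A$, put
$$\widetilde\alpha_f=\operatorname{cores}_{k(V)(t)/F(t)}\big(\alpha_f\cup(t-\omega)\big)\in H^4(F(t)).$$

For each of the finitely many embeddings $k(V)\subset\Omega_\mu$ of Proposition 4.2, choose $\lambda_\mu\in k^*$ such that $|\lambda_\mu|<|\omega-\omega'|$ for every other root $\omega'$ of $h$ in $\overline{\Omega}_\mu$. Embed $F(t)$ in $\Omega_\mu\{z\}$ by
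$$t\mapsto\omega+\lambda_\mu z.$$
Then choose $\delta\in K^*$ with $|\delta|<|h(t)|$ in all these fields.

Let $F'$ be the function field of the Severi–Brauer variety of the degree $n$ symbol algebra
$$(e,\ 1-\delta/h)\quad\text{over }F(t).\tag{7.1}$$
Let $X$ be a smooth projective model of $F'$. It has dimension $4+(n-1)$.

The algebra splits over the rational field $k(y,u,\sqrt[n]e,t)$. Hence $F'(\sqrt[n]e)$ is rational over $k$, and it has degree $n$ over $F'$. In particular $X$ is unirational.

**Step 1: the classes $\widetilde\alpha_f$ become unramified over $F'$.** Let $\nu$ be a discrete valuation of $F'$ that is trivial on $k$, with completion $F'_\nu$.

Suppose first that $\nu$ is nontrivial on $F$. Write $k(V)\otimes_FF'_\nu=\prod M_i$. The valuation of $M_i$ is centred at a non-generic point $x$ of $V$, and $\alpha_f$ comes from $H^3(\mathcal O_{V,x})$. The group $H^3(\mathcal O_{M_i})$ equals the cohomology of the residue field. So the image of $\alpha_f$ in it factors through $H^3(k(x))=0$. Thus $\alpha_f$ dies in every $M_i$. By base change for corestriction, $\widetilde\alpha_f$ dies in $F'_\nu$.

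Suppose next that $\nu$ is trivial on $F$. On $\mathbb P^1_F$, the class $\widetilde\alpha_f$ has residue $\pm\alpha_f$ at $h=0$, residue $\pm\operatorname{cores}_{k(V)/F}\alpha_f$ at infinity, and no others. The residue at infinity is an unramified class of the rational field $F$, so it is zero.

It remains to treat the case $\nu(h)>0$. The residue field of $\nu$ then contains $F[t]/(h)=k(V)$, and
$$\partial_\nu\widetilde\alpha_f=\pm\nu(h)\,(f,u,e).$$
The symbol (7.1) vanishes over $F'$, so its residue $\pm\nu(h)\,(e)$ is zero. Hence $\partial_\nu\widetilde\alpha_f=0$.

**Step 2: they form a large subgroup of $H^4(F')$.** The kernel of $f\mapsto\widetilde\alpha_f|_{F'}$ is $G$-stable, because the construction is defined over $K$. Let $f$ lie in this kernel. By Proposition 3.2, it suffices to show that $\rho(f)=0$.

Fix $\mu$, and write $\Omega=\Omega_\mu$ and $\lambda=\lambda_\mu$. By the choice of $\delta$, the element $1-\delta/h$ is an $n$-th power in $\Omega\{z\}$. So the Severi–Brauer variety becomes a projective space over this field. Cohomology injects under purely transcendental extensions, so $\widetilde\alpha_f$ vanishes over $\Omega\{z\}$.

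Write $k(V)\otimes_F\Omega=\Omega\times\prod_i\Omega_i$, where the first factor is the given embedding. Let $\omega_i\in\Omega_i$ be the image of $\omega$. The first factor contributes $\alpha_f\cup(\lambda z)=\alpha_f\cup(z)$ to the corestriction. In the other factors,
$$t-\omega_i=(\omega-\omega_i)\Big(1+\frac{\lambda z}{\omega-\omega_i}\Big),$$
and the second factor on the right is an $n$-th power by the choice of $\lambda$. Their contributions therefore come from $H^4(\Omega)$.

Thus, over $\Omega\{z\}$,
$$0=\widetilde\alpha_f=\alpha_f\cup(z)+\alpha'\qquad\text{with }\alpha'\in H^4(\Omega).$$
By Lemma 2.2, $\alpha_f$ vanishes over $\Omega$. This holds for every $\mu$, so $\rho(f)=0$ by Proposition 4.2(1).

**Step 3: conclusion.** Steps 1 and 2 show that $H^4_{\rm nr}(X)$ is large. By specialization, it injects into $H^4_{\rm nr}(X_{\mathbb C})$.

Since $F'$ has a rational extension of degree $n$, the group $H^4_{\rm nr}(X,\mathbb Z/n^2)$ is killed by $n$. By (2.1), its reduction modulo $n$ is zero. Lemma 2.1 with $m=0$ shows that $\mathrm{CH}^3(X)[n]$ has large image in $\mathrm{CH}^3(X)/n$.

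The last part of the proof of Theorem A now gives a direct summand $(\mathbb Z/n)^{(\infty)}$ of $\mathrm{Griff}^3(X)$ and of $\mathrm{Griff}^3(X_{\mathbb C})$. ∎
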